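\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\vol}{vol}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Three-manifolds, almost commensurability, and stable complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a three-dimensional form of the Ehrenpreis conjecture. Any two hyperbolic 3--manifolds of finite volume have finite covers which are almost isometric outside a region that, together with a large neighborhood, has an arbitrarily small fraction of the volume. It follows that every such manifold has finite covers with triangulations in which the volume per tetrahedron is arbitrarily close to that of the regular ideal tetrahedron. Hence the stable complexity of Milnor and Thurston equals the simplicial volume for closed orientable aspherical 3--manifolds, which answers a question of Francaviglia, Frigerio and Martelli.
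\end{abstract}

\maketitle

\section{Introduction}

This paper is about how closely two hyperbolic 3--manifolds can be made to resemble each other by passing to finite covers. We begin with an application, in which $v_3$ is the volume of the regular ideal tetrahedron.

\begin{theorem}\label{tri}
Let $M$ be a compact orientable 3--manifold whose interior is hyperbolic of finite volume, and let $\epsilon>0$. Then some finite cover $M^*$ of $M$ has a triangulation with at most $(1+\epsilon)\vol(M^*)/v_3$ tetrahedra.
\end{theorem}

A triangulation here is any way of building the manifold by pairing faces of tetrahedra. Let $\sigma(M)$ be the least number of tetrahedra needed. The \emph{stable complexity} $\sigma_\infty(M)$, introduced by Milnor and Thurston \cite{MT}, is the infimum of $\sigma(M^*)/\deg(M^*\to M)$ over finite covers. It is at least the simplicial volume $\|M\|$, which for hyperbolic $M$ is $\vol(M)/v_3$ \cite{Notes}. Theorem \ref{tri} says that equality holds.

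Francaviglia, Frigerio and Martelli \cite{FFM} showed that equality fails for closed hyperbolic manifolds of dimension at least four. In dimension three they settled the manifolds whose hyperbolic pieces are commensurable with the figure-eight knot complement. They asked about the rest, and related the question to a three-dimensional Ehrenpreis problem. Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} proved the weaker statement, for closed hyperbolic 3--manifolds, in which triangulations are replaced by integral singular cycles.

From now on a \emph{hyperbolic manifold} is a connected, oriented, complete hyperbolic 3--manifold of finite volume, and its finite covers are taken to be connected. A smooth map $f$ between Riemannian 3--manifolds is an \emph{$\epsilon$--map} if
$$(1+\epsilon)^{-1}|v|\le |df(v)|\le(1+\epsilon)|v|$$
for every tangent vector $v$. For a subset $A$ of a hyperbolic manifold $M$, let $A_R$ be the set of points whose open $R$--ball lies in $A$. We call $A$ \emph{$(R,\epsilon)$--full} if $\vol(A_R)\ge(1-\epsilon)\vol(M)$. This property passes to pre-images in finite covers. Two hyperbolic manifolds are \emph{$(R,\epsilon)$--close} if they contain $(R,\epsilon)$--full open sets that are diffeomorphic by an $\epsilon$--map. The main result is:

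\begin{theorem}\label{main}
Let $M$ and $N$ be hyperbolic manifolds, closed or cusped, and let $R,\epsilon>0$. Then $M$ and $N$ have finite covers that are $(R,\epsilon)$--close.
\end{theorem}

The Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM}, says that two closed hyperbolic surfaces have finite covers that are diffeomorphic by an $\epsilon$--map. In dimension three Mostow rigidity forbids this unless $M$ and $N$ are commensurable, so some region has to be discarded. The parameter $R$ is essential. Without it one could pack two manifolds of nearly equal volume with tiny balls and match the balls. With it, a single injective map identifies the whole $R$--ball about most points of one cover with a region of the other.

Cooper and Walsh \cite{CW} studied the covers of closed manifolds by importing structure, through equivariant Dehn-filling, from covers of a cusped manifold that could be understood. Theorem \ref{main} says that, apart from a small region, structure can be imported from any hyperbolic manifold into any other. We use two tools from their paper: equivariant fillings, and the surfaces that are not fibers which exist once the homology has rank two. Importing from fillings of the figure-eight knot complement gives Theorem \ref{tri}, and with \cite{FFM} it gives:

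\begin{corollary}\label{all}
If $M$ is a closed, orientable, irreducible 3--manifold with infinite fundamental group then $\sigma_\infty(M)=\|M\|$.
\end{corollary}

The proof of Theorem \ref{main} depends on the work of Agol \cite{Agol} and Wise \cite{Wise}, and has three steps. In Section \ref{convex} we fill most of a finite cover with disjoint convex handlebodies. In Section \ref{maps} we map most of a cover of $N$ to $M$ by an $\epsilon$--map, which is far from injective. This step rests on an argument of Bowen \cite{Bowen}, first combined with subgroup separability by Lackenby, Long and Reid \cite{LLR}. It is a geometric counterpart of the approximation theorem of Bowen and Tucker-Drob \cite{BT} that is used in \cite{FLPS}. The last step makes the map injective. Passing to a further cover on one side calls for a further cover on the other, and there is no evident reason for this process to stop. In Section \ref{graphs} we show that malnormality can be pulled back by an $\epsilon$--map, and this lets us prescribe both covers at the same time. The theorems above are proved in Section \ref{applications}.

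Our covers need not be regular and we have no bound on their degrees. We also do not know whether, for closed $M$ and $N$, they can be chosen to be Dehn-fillings of one hyperbolic manifold whose volume is at most $1+\epsilon$ times theirs.

\section{Convex handlebodies}\label{convex}

We need the following consequences of \cite{Agol} for a closed hyperbolic manifold $M$. The group $\pi_1M$ is virtually compact special, and its finitely generated subgroups are separable. Also some finite cover of $M$ fibers over the circle and has first Betti number at least $2$.

A compact submanifold of $M$ is \emph{convex} if every component of its pre-image in $\HH$ is convex. Its components are then $\pi_1$--injective, with convex cocompact fundamental groups.

\begin{proposition}\label{packing}
Let $M$ be a closed hyperbolic manifold and let $R,\epsilon>0$. Then there are a finite cover $M'$ of $M$, an $(R,\epsilon)$--full subset $U\subset M'$ which is a finite disjoint union of convex handlebodies, and a non-zero class in $H^1(M';\ZZ)$ which vanishes on $U$.
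\end{proposition}

\begin{proof}
We may assume that $\beta_1(M)\ge2$ and that $\psi\in H^1(M;\ZZ)$ is the class of a fibration. Fibered classes lie in the cones on open top-dimensional faces of the unit ball of the Thurston norm \cite{Norm}. So the vertices of this ball are not fibered, and they span the cohomology; compare \cite[Lemma 5.4]{CW}. Represent an integral multiple of each vertex by an incompressible surface with non-separating components. No component is a fiber, since the others would then be parallel to it. Each component is therefore quasi-Fuchsian \cite{Notes,Bonahon}. We thus have finitely many connected quasi-Fuchsian surfaces whose dual classes span $H^1(M;\mathbb{Q})$.

For each such surface $S$, let $C$ be the closed $1$--neighborhood of the convex core of $\HH/\pi_1S$. It is homeomorphic to $S\times[0,1]$. By separability the immersion $C\to M$ lifts to an embedding in a finite cover. Let $M_0$ be a finite regular cover of $M$ that factors through all of these covers. One component of the pull-back of $C$ to $M_0$ is embedded, so by regularity each component is embedded, although different components may intersect. The classes dual to these components add up to the pull-back of the class dual to $S$. Hence among all the components, for all $S$, we can choose $C_1,\dots,C_k$ whose dual classes $\phi_1,\dots,\phi_k$ are non-zero and have the pull-back of $\psi$ in their rational span.

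Each $C_i$ is a convex, non-separating product in $M_0$. Let $M_{i,n}$ be the $n$--fold cyclic cover of $M_0$ given by $\phi_i$. It consists of $n$ copies of $C_i$ and $n$ copies of $M_0\setminus C_i$, arranged in a cycle. Remove one copy of $M_0\setminus C_i$ and call the remainder $B_i$. It has three properties.
\begin{enumerate}
\item $B_i$ is compact and locally convex, since near each boundary point it coincides with a copy of $C_i$.
\item $\phi_i$ vanishes on $B_i$, since $B_i$ lifts to the infinite cyclic cover.
\item $B_i$ is $(R,\epsilon/k)$--full for large $n$, since the $R$--neighborhood of the removed piece has volume bounded independently of $n$.
\end{enumerate}

Fix such an $n$, and let $M'$ be a finite cover of $M_0$ that factors through every $M_{i,n}$. The intersection of the pre-images of $B_1,\dots,B_k$ is compact, locally convex and $(R,\epsilon)$--full. The components of its pre-image in $\HH$ are closed, connected and locally convex, hence convex. By compactness there is a positive lower bound on the distance between two of them. A small closed metric neighborhood $U$ of the intersection is therefore a convex 3--dimensional submanifold, and it deformation retracts to the intersection.

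Every $\phi_i$ vanishes on $U$. This provides the required class, and shows that $U\ne M'$. It also shows that $\psi$ vanishes on $U$, so the group of each component of $U$ lies in the fiber group of $M$. It has infinite index there, because the limit set of the fiber group is the whole sphere and that of the component is not. A subgroup of infinite index in a surface group is free. Finally, a compact, orientable, irreducible 3--manifold with boundary and with free fundamental group is a handlebody.
\end{proof}

\section{Almost isometries and free groups}\label{maps}

We first record how paths lift. An $\epsilon$--map is a local diffeomorphism, so a lift of a path is determined by either of its endpoints.

\begin{lemma}\label{lift}
Let $D$ be an open subset of a hyperbolic manifold or of $\HH$. Let $f$ be a $1$--map from $D$ to a hyperbolic manifold or to $\HH$, and let $y\in D_L$.
\begin{itemize}
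\item[(i)] Every path of length $\ell<L/2$ starting at $f(y)$ lifts to a path of length at most $2\ell$ starting at $y$.
\item[(ii)] If $D\subset\HH$ and the target is $\HH$, then on the ball of radius $L/4$ about $y$ the map $f$ is injective and changes distances by a factor of at most $2$.
\end{itemize}
\end{lemma}

\begin{proof}
A partial lift has length at most $2\ell$, so it stays in a compact subset of $D$ and can be continued. This proves (i). For (ii), lifting radii gives a $2$--Lipschitz section $s$ of $f$ over the ball of radius $L/2$ about $f(y)$. The ball of radius $L/4$ about $y$ maps into that ball, and $s\circ f$ is the identity on it by uniqueness of lifts.
\end{proof}

The next lemma is a version of the main result of Bowen \cite{Bowen}. We include his argument, which is short in this case.

\begin{lemma}\label{bowen}
Let $H$ be a convex handlebody in a hyperbolic manifold, let $M$ be a closed hyperbolic manifold, and let $\delta>0$. Then some finite cover of $H$ admits a $\delta$--map to $M$.
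\end{lemma}

\begin{proof}
Cut $H$ along discs to get a ball, and lift it to $P\subset\HH$. Then $H$ is recovered from $P$ by pairing discs $E_i^-,E_i^+\subset\partial P$ using elements $s_1,\dots,s_g$ of $G=PSL(2,\mathbb{C})$, where $s_iE_i^-=E_i^+$.

Write $M=\Lambda\backslash\HH$. The space $\Omega=\Lambda\backslash G$ is compact and has a probability measure $\mu$ that is invariant under right translation. A point $\omega\in\Omega$ gives a local isometry $p\mapsto\omega p$ from $\HH$ to $M$. Partition $\Omega$ into finitely many Borel sets $\Omega_a$ of small diameter. The numbers $w_a=\mu(\Omega_a)$ and $w^i_{ab}=\mu(\Omega_as_i\cap\Omega_b)$ satisfy
$$\sum_b w^i_{ab}=w_a,\qquad \sum_a w^i_{ab}=w_b .$$
These equations are homogeneous with integer coefficients. So they have a non-zero solution in non-negative integers which vanishes wherever the given solution does. Use this integer solution from now on.

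Take a finite set $X$ with $w_a$ elements labelled $a$, and choose $\omega_x\in\Omega_a$ for each $x$ labelled $a$. For each $i$ choose a permutation $\tau_i$ of $X$ sending exactly $w^i_{ab}$ elements labelled $a$ to elements labelled $b$. Then
$$\omega_{\tau_i(x)}=\omega_x\,s_i\exp(\xi_{x,i}),$$
where the elements $\xi_{x,i}$ of the Lie algebra are uniformly as small as we like if the partition is fine enough.

Form a finite cover of $H$ from $X\times P$ by identifying $(x,s_ip)$ with $(\tau_i(x),p)$ for $p\in E_i^-$. Fix disjoint collars of the discs $E_i^+$ in $P$, and a smooth function $\beta$ on them which is $1$ near $E_i^+$ and $0$ near the other end. These choices do not depend on the partition. Outside the collars put $f(x,p)=\omega_xp$. At a point $s_ip$ of the collar of $E_i^+$ put
$$f(x,s_ip)=\omega_x\,s_i\exp\big(\beta(s_ip)\,\xi_{x,i}\big)\,p .$$
Near $E_i^+$ this is $\omega_{\tau_i(x)}p$, so $f$ is a smooth map on the cover. It is a $\delta$--map when the $\xi_{x,i}$ are small. Restrict it to one component.
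\end{proof}

\begin{proposition}\label{oneway}
Let $M$ and $N$ be closed hyperbolic manifolds and let $L,\delta>0$. Then there are a finite cover $N'$ of $N$, an $(L,\delta)$--full open set $D\subset N'$, a $\delta$--map $f\colon D\to M$, and a non-zero class in $H^1(N';\ZZ)$ which vanishes on $D$.
\end{proposition}

\begin{proof}
By Proposition \ref{packing} we may assume that $N$ contains an $(L,\delta)$--full union $U$ of disjoint convex handlebodies on which a non-zero class vanishes. For each component $H$ of $U$ let $\hat H\to H$ be a connected cover given by Lemma \ref{bowen}. Since $\pi_1\hat H$ is separable in $\pi_1N$, there is a finite regular cover $N'\to N$ with $\pi_1N'\cap\pi_1H\subset\pi_1\hat H$ for every $H$. Each component of the pre-image of $H$ then covers $\hat H$, and so has a $\delta$--map to $M$. Take $D$ to be the pre-image of the interior of $U$.
\end{proof}

\section{Malnormal graphs and prescribed covers}\label{graphs}

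Let $\Theta$ be a finite graph, possibly disconnected, which is piecewise smoothly embedded in a closed hyperbolic manifold $M$. We call $\Theta$ \emph{malnormal} if the components of its pre-image in $\HH$ are quasi-isometrically embedded trees, and no non-trivial element of $\pi_1M$ preserves two of them. The groups of the components of $\Theta$ then form a malnormal family of quasiconvex subgroups.

For example, a spine of a disjoint union $U$ of convex handlebodies is malnormal. Indeed an element that preserves a closed convex set has its axis in that set, and distinct components of the pre-image of $U$ are disjoint.

Deep regular covers of a malnormal graph can be prescribed exactly. This is a known consequence of Wise's malnormal special quotient theorem.

\begin{theorem}\label{wise}
Let $\Theta\subset M$ be malnormal, with components $\Theta_a$. There are subgroups $F_a$ of finite index in $\pi_1\Theta_a$ with the following property. For any normal subgroups $K_a$ of finite index in $\pi_1\Theta_a$ with $K_a\subset F_a$, there is a finite regular cover of $M$ in which, for every $a$, each component of the pre-image of $\Theta_a$ is the cover corresponding to $K_a$.
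\end{theorem}

\begin{proof}
Let $\Gamma$ be the quotient of $\pi_1M$ by the normal closure of the $K_a$. The group $\pi_1M$ is hyperbolic and virtually compact special, and the $\pi_1\Theta_a$ form a malnormal family of quasiconvex subgroups. The malnormal special quotient theorem \cite{Wise,AGM} gives subgroups $F_a$ of finite index such that $\Gamma$ is virtually special, and hence residually finite, for all $K_a$ as in the statement. By Osin's Dehn-filling theorem \cite{Osin}, the finite groups $\pi_1\Theta_a/K_a$ inject into $\Gamma$ provided the $K_a$ miss a certain finite set of non-trivial elements. We arrange this by shrinking the $F_a$. A finite quotient of $\Gamma$ into which all these finite groups inject gives the cover.
\end{proof}

Now let $f\colon D\to M$ be a $1$--map. A \emph{subgraph} of $f^{-1}(\Theta)$ is a finite union $Y$ of pre-images of vertices and lifts of closed edges. The map $f\colon Y\to\Theta$ is locally injective, so it takes reduced edge paths to reduced edge paths and is $\pi_1$--injective. The point of the next result is that $L$ does not depend on $N$ or $f$.

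\begin{proposition}\label{pullback}
For each malnormal graph $\Theta\subset M$ there is $L>0$ with the following property. If $D$ is an open subset of a closed hyperbolic manifold $N$ and $f\colon D\to M$ is a $1$--map, then every subgraph $Y$ of $f^{-1}(\Theta)$ contained in $D_L$ is malnormal in $N$.
\end{proposition}

\begin{proof}
Parametrize each edge of $\Theta$ by the unit interval, and lift the parametrization to $Y$. There are constants $\lambda,c$ such that every lift $\gamma$ to $\HH$ of a reduced path in $\Theta$ satisfies
$$|s-t|/\lambda-c\ \le\ d(\gamma(s),\gamma(t))\ \le\ \lambda|s-t| .$$
By Lemma \ref{lift}(ii), a lift of a reduced path in $Y$ satisfies the same inequalities, with $2\lambda$ in place of $\lambda$, whenever $|s-t|<L/8\lambda$. In $\HH$ a path that is a quasi-geodesic on all sufficiently long subintervals of a fixed length is a global quasi-geodesic \cite[Chapter 3]{CDP}. So for large $L$ these lifts are quasi-geodesics, with constants that depend only on $\lambda$ and $c$. It follows that the components of the pre-image of $Y$ are quasi-isometrically embedded trees. Also there is $K=K(\lambda,c)$ such that every line in one of these trees is within Hausdorff distance $K$ of a geodesic.

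Suppose $g\ne1$ in $\pi_1N$ preserves two of the trees. It acts freely on them, so it translates a line $\gamma$ in the first and a line $\gamma'$ in the second. Both lines are within Hausdorff distance $K$ of the axis of $g$. Let $W$ be the open $(L-K)$--neighborhood of this axis. It is convex, it lies in the pre-image of $D$, and for $L>2K$ it contains both lines. Thus $f$ lifts to $\tilde f\colon W\to\HH$, and $\tilde f\circ g=h\circ\tilde f$ for some $h\in\pi_1M$.

The images $\tilde f(\gamma)$ and $\tilde f(\gamma')$ are lines in the pre-image of $\Theta$, and $h$ translates each of them. In particular $h\ne1$. Since $\Theta$ is malnormal the two lines lie in the same tree. Each is the axis of $h$ in that tree, so they coincide.

Choose $u\in\gamma$, and let $u'\in\gamma'$ be the point with $\tilde f(u')=\tilde f(u)$. There is $u''\in\gamma'$ with $d(u,u'')\le2K$. Then $\tilde f(u')$ and $\tilde f(u'')$ are at most $4K$ apart, so the parameters of $u'$ and $u''$ differ by at most $\lambda(4K+c)$. Hence
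$$d(u,u')\le 2K+2\lambda^2(4K+c).$$
By Lemma \ref{lift}(ii) the map $\tilde f$ is injective on the ball of radius $(L-2K)/4$ about $u$. For large $L$ this forces $u=u'$, so the two trees are the same.
\end{proof}

\section{Applications to 3--manifolds}\label{applications}

\begin{proof}[Proof of Theorem \ref{main} for closed manifolds]
Fix a small $\delta\in(0,1)$ and put $\kappa=(1+\delta)^3$. A $\delta$--map distorts volume by a factor of at most $\kappa$.

\emph{The two graphs.} By Proposition \ref{packing} there is a finite cover $M'$ of $M$ containing a $(4R,\delta)$--full union $U$ of disjoint convex handlebodies on which a non-zero class vanishes. Let $\Theta$ be a spine of $U$ with one vertex in each component, and choose a Lipschitz deformation retraction of $U$ to $\Theta$. The path that it assigns to $u\in U$ will be called the \emph{track} of $u$. Let $\ell$ be larger than the diameter of $M'$, the length of every track, and the length of every edge of $\Theta$. Let $L>2\ell$ be as in Proposition \ref{pullback} for $\Theta$.

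Apply Proposition \ref{oneway} to get a finite cover $N'$ of $N$, an $(L+5\ell+2R,\delta)$--full open set $D\subset N'$ on which a non-zero class vanishes, and a $\delta$--map $f\colon D\to M'$. Let $Y$ consist of all the vertices and closed edges of $f^{-1}(\Theta)$ that lie in the compact set $D_L$. Both $\Theta\subset M'$ and $Y\subset N'$ are malnormal.

\emph{Counting sheets.} Let $d$ be the largest number of vertices of $Y$ over a single vertex of $\Theta$. Join that vertex to any $u\in M'$ by a path shorter than $\ell$, and lift the path in each direction. This shows that $u$ has at least $d$ pre-images in $D$, and at most $d$ in $D_{L+2\ell}$. The first statement gives
\begin{equation}\label{volumes}
d\vol(M')\le\kappa\vol(N').
\end{equation}
The second shows that $d\ge1$, and that the points of $D_{L+2\ell}$ which map outside $U_{4R}$ have total volume at most $\kappa d\delta\vol(M')\le\kappa^2\delta\vol(N')$.

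Let $V$ be the open set of points of $D$ that are more than $L+4\ell$ from $N'\setminus D$ and map into the interior of $U$. If $y\in D_{L+5\ell+2R}$ and $f(y)\in U_{4R}$ then $y\in V_{2R}$. Therefore
\begin{equation}\label{full}
V\text{ is }(2R,\ \delta+\kappa^2\delta)\text{--full in }N'.
\end{equation}
For $y\in V$, lift the track of $f(y)$ starting at $y$. The lift ends in $f^{-1}(\Theta)\cap D_{L+2\ell}$, and this set lies in $Y$ because edges of $\Theta$ are shorter than $\ell$. So the lifted tracks give a homotopy in $D$ that moves $V$ into $Y$.

\emph{Prescribing both covers.} Add isolated vertices to $Y$ until there are exactly $d$ over each vertex of $\Theta$. The edges over a given edge of $\Theta$ then define a partial permutation of a set with $d$ elements, which we complete to a permutation. As in Hall \cite{Hall}, this embeds $Y$ in a $d$--fold cover $\hat Y\to\Theta$, possibly disconnected.

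For each component $\Theta_a$ choose a normal subgroup $K_a$ of finite index in $\pi_1\Theta_a$ such that:
\begin{enumerate}
\item $K_a$ lies in the subgroup given by Theorem \ref{wise} for $\Theta\subset M'$;
\item for each component $Y_b$ of $Y$ over $\Theta_a$, the group $K_a\cap\pi_1Y_b$ lies in the subgroup given by Theorem \ref{wise} for $Y\subset N'$;
\item $K_a$ acts trivially on the fiber of $\hat Y\to\Theta$.
\end{enumerate}
In (2) we view $\pi_1Y_b$ as a subgroup of $\pi_1\Theta_a$ by means of $f$. The condition can be met because finitely generated subgroups of free groups are separable \cite{Hall}.

Theorem \ref{wise} gives a cover $M''\to M'$, of degree $m$ say, which realizes the groups $K_a$. It also gives a cover $N''\to N'$, of degree $n$ say, which realizes the groups $K_a\cap\pi_1Y_b$. Let $\Theta''\subset M''$ and $Y''\subset N''$ be the pre-images of $\Theta$ and $Y$. Write $k\cdot Z$ for the disjoint union of $k$ copies of $Z$.

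The fiber product $Y\times_\Theta\Theta''$ covers $Y$ with degree $m$, and $Y''$ covers $Y$ with degree $n$. In both, every component over $Y_b$ is the regular cover corresponding to $K_a\cap\pi_1Y_b$. This gives the first isomorphism below, and (3) gives the second:
\begin{equation}\label{embed}
m\cdot Y''\ \cong\ n\cdot(Y\times_\Theta\Theta'')\ \subset\ n\cdot(\hat Y\times_\Theta\Theta'')\ \cong\ nd\cdot\Theta''.
\end{equation}

A primitive integral class on $N''$ vanishes on the pre-image of $D$. Let $N^*\to N''$ be the associated cyclic cover of degree $m$. It is connected, and the pre-image $Y^*$ of $Y$ in it is $m\cdot Y''$. In the same way there is a connected cyclic cover $M^*\to M''$ of degree $nd$ in which the pre-image $\Theta^*$ of $\Theta$ is $nd\cdot\Theta''$. Thus \eqref{embed} is an injective map $\iota\colon Y^*\to\Theta^*$ that covers $f$.

\emph{Thickening.} Let $B\subset N^*$ be the pre-image of $V$, and write $f$ also for its composite with the projection to $N'$. Given $y\in B$, lift the track of $f(y)$ starting at $y$, to reach a point $q(y)\in Y^*$. Then lift the reversed track to $M^*$ starting at $\iota(q(y))$, and call the endpoint $h(y)$. The map $h\colon B\to M^*$ is a continuous lift of $f$, so it is a $\delta$--map.

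It is also injective. The point $h(y)$ determines $f(y)$ and its track. Lifting this track from $h(y)$ recovers $\iota(q(y))$, and hence $q(y)$. Lifting it backwards from $q(y)$ recovers $y$.

So $h$ is a diffeomorphism onto an open set $A\subset M^*$, and $h(B_{2R})\subset A_R$ by Lemma \ref{lift}(i). By \eqref{volumes},
$$\vol(M^*)=mnd\vol(M')\le\kappa\, mn\vol(N')=\kappa\vol(N^*).$$
Together with \eqref{full} this gives
$$\frac{\vol(B_R)}{\vol(N^*)}\ge1-\delta-\kappa^2\delta,\qquad
\frac{\vol(A_R)}{\vol(M^*)}\ge\frac{1-\delta-\kappa^2\delta}{\kappa^{2}}.$$
For small $\delta$ the covers $M^*$ and $N^*$ are therefore $(R,\epsilon)$--close.
\end{proof}

Suppose now that $M$ has cusps. Choose a slope on each cusp, and let $O_n$ be the orbifold Dehn-filling along these slopes with cone angle $2\pi/n$. By Thurston's Dehn surgery theorem \cite{Notes}, $O_n$ is hyperbolic for large $n$ and converges geometrically to $M$. Moreover $\vol(O_n)\to\vol(M)$, the lengths of the core curves tend to zero, and their tube radii tend to infinity. By Selberg's lemma $O_n$ has a finite manifold cover. Every such cover is an equivariant Dehn-filling of a cover of $M$ of the same degree.

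\begin{proof}[Proof of Theorem \ref{main} in general]
Let $M$ be cusped and let $\delta>0$. A large compact core of $M$ has $(8R,\delta)$--full interior. For large $n$ its inclusion in $O_n$ is isotopic, in the complement of the core curves, to an embedding that is a $\delta$--map. This embedding lifts to finite covers. Since $\vol(O_n)\to\vol(M)$, every finite manifold cover of $O_n$ is $(4R,O(\delta))$--close to the corresponding cover of $M$. The same holds for $N$ if it has cusps.

Apply the closed case, with constants $(4R,\delta)$, to manifold covers of these fillings. We obtain a chain of at most three $(4R,O(\delta))$--close pairs leading from a cover of $M$ to a cover of $N$. Compose the diffeomorphisms where the composite is defined. At each composition the discarded fractions of the volume add, up to a bounded factor, and by Lemma \ref{lift}(i) the radius is at worst halved. So the two ends of the chain are $(R,O(\delta))$--close.
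\end{proof}

Next we use Theorem \ref{main} to move triangulations from one manifold to another. For cusped $M$, the numbers $\sigma(M)$ and $\sigma_\infty(M)$ refer to a compact core.

\begin{proposition}\label{transfer}
If $M$ and $N$ are hyperbolic manifolds and $N$ is closed, then
$$\frac{\sigma_\infty(M)}{\vol(M)}\le\frac{\sigma(N)}{\vol(N)}.$$
\end{proposition}

\begin{proof}
Fix $\eta<1/100$ such that $100\eta$ is less than the injectivity radius of $N$. Choose a finite set $\Pi\subset N$ which is $\eta$--separated, $2\eta$--dense and in general position, and let $\mathcal T$ be its Delaunay triangulation. Any two triangulations of a closed 3--manifold are related by $1$--$4$ and $2$--$3$ moves and their inverses \cite{Pachner,RST}. Fix a sequence of $k$ such moves from $\mathcal T$ to a triangulation with $\sigma(N)$ tetrahedra. All implied constants below depend only on these choices.

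First let $M$ be closed. After passing to a cover, its injectivity radius exceeds $1$. Take $(4,\delta)$--close covers $M^*$ and $N^*$, with diffeomorphism $h\colon B\to A$ where $B\subset N^*$. Let $\Pi^*$ and $\mathcal T^*$ be the lifts of $\Pi$ and $\mathcal T$ to $N^*$. The set $h(\Pi^*\cap B_1)$ is $\eta/2$--separated. Add points to it one at a time, each at distance at least $3\eta$ from all the earlier ones, until this is no longer possible. For small $\delta$ no point is added in $h(B_2)$. Perturb the result very slightly into general position, and let $\mathcal S$ be its Delaunay triangulation of $M^*$.

Near a vertex in $h(B_3)$ the vertex set of $\mathcal S$ is, up to isometry, a small perturbation of one of the finitely many local configurations in $\Pi$. These are in general position. So for small $\delta$ the tetrahedra of $\mathcal T^*$ with a vertex in $B_3$ correspond exactly to those of $\mathcal S$ with a vertex in $h(B_3)$. The balls of radius $\eta/5$ about the remaining vertices are disjoint, and they miss $B_4$ and $h(B_4)$ respectively. Each vertex lies in a bounded number of tetrahedra. Thus the two triangulations \emph{agree off $b$ tetrahedra}, where $b=O(\delta)\vol(M^*)$. By this we mean that after setting aside at most $b$ tetrahedra of each, the remaining tetrahedra and the face pairings among them are isomorphic.

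A move on $\mathcal T$ replaces at most four tetrahedra by at most four others. It lifts to a family of moves on $\mathcal T^*$ involving disjoint sets of tetrahedra. Perform all of them. If a lifted move involves no tetrahedron that was set aside, perform it on $\mathcal S$ as well. At most $b$ lifted moves are left over, and for each of these we set aside all the tetrahedra involved, on both sides. The new triangulations agree off $5b$ tetrahedra. After $k$ steps $M^*$ has a triangulation with at most
$$\sigma(N)\frac{\vol(N^*)}{\vol(N)}+5^kb=\left(\frac{\sigma(N)}{\vol(N)}+O(\delta)\right)\vol(M^*)$$
tetrahedra. This proves the closed case.

If $M$ has cusps, run the same argument for a manifold cover of $O_n$. Let $J\subset M^*$ be the pre-image of the core curves. Take $n$ so large that this geodesic link has tube radius at least $1$ and length at most $\delta\vol(M^*)$. We may assume that $J$ is transverse to $\mathcal S$. It meets $O(\delta)\vol(M^*)$ tetrahedra, each in one geodesic arc. Set these tetrahedra aside at the start, together with their partners in $\mathcal T^*$, so that the moves on $\mathcal S$ never change them.

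At the end remove a thin tube about $J$. Give each punctured face a fixed symmetric triangulation with no new vertices on its outer edges. Each drilled tetrahedron can then be triangulated with a bounded number of tetrahedra, leaving its other faces unchanged. This triangulates a cover of the compact core of $M$, at an extra cost of $O(\delta)\vol(M^*)$. Since $\vol(O_n)\to\vol(M)$ the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tri} and Corollary \ref{all}]
The example below gives closed hyperbolic manifolds $N$ with $\sigma(N)/\vol(N)$ arbitrarily close to $1/v_3$. Theorem \ref{tri} is therefore a consequence of Proposition \ref{transfer}.

For the corollary, let $c_\infty$ be the stabilization over finite covers of Matveev's complexity \cite{Matveev}. It is at most $\sigma_\infty$. By \cite[Section 5]{FFM}, it equals $\sigma_\infty$ for the manifolds in the corollary, it is additive under the JSJ decomposition, and it vanishes on Seifert fibered pieces. By Theorem \ref{tri}, $\sigma_\infty(M)$ is thus at most the total volume of the hyperbolic pieces divided by $v_3$. This number is $\|M\|$, which is also a lower bound.
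\end{proof}

\subsection{An example}\label{example}

Manifolds $N$ of the required kind were constructed by Dehn-filling in \cite{FFM}. Here is the argument for the figure-eight knot exterior $E$. The interior of $E$ is made of two regular ideal tetrahedra, so $\vol(E)=2v_3$ and the dual spine $P$ has two vertices. Choose a meridian on $\partial E$ whose projection to $P$ is in general position. Let $c$ be the number of points at which the projection crosses itself or an edge of $P$.

Let $O_n$ be the orbifold filling along the meridian, with $n$ large. Let $N\to O_n$ be a regular manifold cover of degree $d$. It is an equivariant Dehn-filling of a cover $\tilde E$ of $E$. Each boundary torus of $\tilde E$ covers $\partial E$ with the same degree $nj$, so there are $d/nj$ of them. The image of $\pi_1\partial E$ in the orbifold group is infinite, so by residual finiteness we can take $j$ as large as we like.

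To the pre-image of $P$ attach one meridian disc of each filling solid torus, along a curve that covers the chosen meridian $n$ times. The result is a simple 2--complex in $N$ whose complement is a union of open balls. It has at most
$$2d+cn\cdot\frac{d}{nj}=d\left(2+\frac cj\right)$$
vertices. For a closed irreducible 3--manifold other than $S^3$, $\mathbb{RP}^3$ and $L(3,1)$, the number of vertices of any such complex is at least $\sigma$ \cite{Matveev}. Hence
$$\frac{\sigma(N)}{\vol(N)}\le\frac{2+c/j}{\vol(O_n)},$$
and the right side tends to $1/v_3$ as $n$ and $j$ tend to infinity.

\end{document}
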